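\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sn}[1]{\mathbf{S}^{#1}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\GL}[1]{\mathrm{GL}_{#1}(\R)}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
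\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newtheorem{questionintro}{Question}

\title[Discompacity and topology of affine manifolds]
{Discompacity and the topology of closed affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the linear holonomy of a closed affine $n$-manifold has
discompacity at most $d$, then its universal cover is an increasing union of
compact manifolds built from handles of index at most $d-1$. This bound is
optimal. It was known for $d=1$ by a theorem of Carri\`ere, and for $n=3$ by a
theorem of Choi. We deduce that in discompacity two, and in particular for closed
flat pseudo-Riemannian manifolds of signature $(2,n-2)$, the universal cover is
diffeomorphic to $\R^n$. We also show that closed flat pseudo-Riemannian manifolds
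of any signature are prime, and that the fundamental group of a closed affine
manifold of dimension at least two with parallel volume has one end. The proof
turns the description of diverging sequences of affine maps by their Cartan
projections into a bound on the indices of a Morse function.
\end{abstract}

\maketitle

\section{Introduction}
An \emph{affine manifold} is a manifold $M$ of dimension $n$ with a flat
torsion-free connection $\nabla$. Its universal cover has a local diffeomorphism
$\delta\colon\Mt\to\R^n$, the \emph{developing map}, which is equivariant for a
\emph{holonomy morphism} $\rho$ from $\pi_1(M)$ to the affine group. The linear
parts of the elements of $\rho(\pi_1(M))$ form the \emph{linear holonomy group}
$\Lambda\subset\GL{n}$. One says that $M$ is \emph{complete} if $\delta$ is a
diffeomorphism, and that it has \emph{parallel volume} if $\abs{\det}=1$ on
$\Lambda$.

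The universal cover of a closed affine manifold need not be contractible. For
$2\leq d\leq n$, the product
\begin{equation}\label{eqHopf}
 \big(\langle 2\id\rangle\backslash(\R^d\setminus\{0\})\big)\times\mathbf{T}^{n-d}
\end{equation}
of a Hopf manifold with a flat torus is covered by the complement in $\R^n$ of a
subspace of codimension $d$, which has the homotopy type of $\Sn{d-1}$. The
missing subspace is an attractor for the holonomy, and $d$ is the number of
directions that the holonomy contracts. Carri\`ere defined this number for every
linear group in \cite{carriere}. Denoting by
$\sigma_1(u)\leq\dots\leq\sigma_n(u)$ the singular values of $u\in\GL{n}$, the
\emph{discompacity} of $\Lambda$ is
\[
 \disc(\Lambda)=\#\Big\{j\in\{1,\dots,n\}\ \Big|\ \inf_{u\in\Lambda}\sigma_j(u)=0\Big\},
\]
and we write $\disc(M)=\disc(\Lambda)$. A parallel volume forces
$\disc(M)\leq n-1$, and a parallel metric of signature $(p,q)$ forces
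$\disc(M)\leq\min(p,q)$.

\subsection{Handlebodies in the universal cover}
Carri\`ere proved that if $M$ is closed and $\disc(M)\leq1$, then $\delta$ is a
diffeomorphism onto a convex open set. This is the main step in his proof that
closed flat Lorentzian manifolds are complete \cite{carriere}. The example
\eqref{eqHopf} shows that convexity is lost in higher discompacity, and suggests
what should replace it.

\begin{questionintro}\label{questionmain}
Let $M$ be a closed affine manifold with $\disc(M)\leq d$. Does the homology of
$\Mt$ vanish in all degrees $i\geq d$? For $d=2$, is $\Mt$ diffeomorphic to
$\R^n$?
\end{questionintro}

This problem grew out of Carri\`ere's work and was taken up by Choi
\cite{choimemoir,choicover}. He proved in \cite{choicover} that the universal
cover of a closed affine \emph{three}-manifold of discompacity at most two is
diffeomorphic to $\R^3$. To our knowledge, no answer was known for any pair
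$(n,d)$ with $n\geq4$ and $2\leq d\leq n-1$. We answer both parts of Question
\ref{questionmain} positively in every dimension.

We call \emph{$k$-handlebody} a compact manifold with boundary, possibly
disconnected, which is built from the empty set by attaching handles of index at
most $k$. We call \emph{developing cover} of $M$ any quotient of $\Mt$ by a
subgroup of $\Ker\rho$. These are the connected covers on which $\delta$ is
defined. They include $\Mt$ and the \emph{holonomy cover}
$\Ker\rho\backslash\Mt$.

\begin{theoremintro}\label{theoremhandles}
Let $M$ be a closed affine manifold of dimension $n$ with $\disc(M)\leq d$, where
$1\leq d\leq n-1$, and let $N$ be a developing cover of $M$. Then every compact
subset of $N$ lies in the interior of an $n$-dimensional $(d-1)$-handlebody
smoothly embedded in $N$. In particular $H_i(N)=0$ for all $i\geq d$, with any
coefficients.
\end{theoremintro}

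The holonomy is not assumed to be discrete, and the developing map is not assumed
to be injective. The manifolds \eqref{eqHopf} show that the bound $d-1$ cannot be
lowered. Theorem \ref{theoremhandles} is proved in section \ref{sectionhandles}.

\subsubsection{About higher convexity}
Choi's argument has two steps. He shows in every dimension that a closed affine
manifold of discompacity at most $d$ is \emph{$d$-convex}. For $d=2$, this means
that an affine map defined on a tetrahedron minus the interior of one face
extends to the whole tetrahedron. He then shows that a simply connected
$2$-convex affine three-manifold is diffeomorphic to $\R^3$.

The second step fails in dimension four. The complement of three complex affine
lines in general position in $\C^2$ is $2$-convex, because an affine subspace of
positive dimension cannot meet a tetrahedron only in the interior of one face.
But this complement has the homotopy type of the $2$-skeleton of $\mathbf{T}^3$
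by a theorem of Hattori \cite{hattori}, so its universal cover is not
contractible. Our proof therefore avoids $d$-convexity, and uses the dynamics of
the holonomy directly.

\subsection{The weak Markus conjecture in discompacity two}
Markus conjectured that closed affine manifolds with parallel volume are
complete. The published cases of this conjecture include discompacity one
\cite{carriere} and nilpotent holonomy \cite{fgh}. Other cases are known for
\emph{Kleinian} manifolds, which are the quotients of open subsets of $\R^n$:
flat Hermite--Lorentz metrics \cite{tholozan}, flat metrics of signature $(2,2)$
\cite{dgh1}, and virtually solvable holonomy \cite{dgh2}.

The topological part of the conjecture says that $\Mt$ should be diffeomorphic to
$\R^n$. It is called the \emph{weak Markus conjecture} in \cite{choicover}. We
prove it in discompacity two, where the volume assumption is not even needed.

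\begin{theoremintro}\label{theoremcell}
Let $M$ be a closed affine manifold of dimension $n$ with $\disc(M)\leq2$. Then
$\Mt$ is diffeomorphic to $\R^n$. This holds in particular for closed flat
pseudo-Riemannian manifolds of signature $(2,n-2)$, and for closed affine
four-manifolds with a parallel symplectic form.
\end{theoremintro}

Theorem \ref{theoremcell} is proved in Paragraph \ref{subsectioncell}. It implies
that a closed flat manifold of signature $(2,n-2)$ with virtually solvable
fundamental group is complete, with no Kleinian assumption (see Corollary
\ref{corollarycomplete}).

\subsection{Ends and connected sums}
Goldman asked whether closed affine three-manifolds are prime (see
\cite{choiprime}), and the question makes sense in every dimension. Smillie
\cite{smillie} proved that the holonomy of a closed affine manifold cannot factor
through a free product of finite groups, and Goldman and Hirsch \cite{gh1}
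extended his method. These obstructions rely on the vanishing of the top-degree
cohomology of the group, so they do not apply to connected sums of aspherical
manifolds.

We call \emph{contraction} a linear map whose eigenvalues all have modulus less
than $1$.

\begin{theoremintro}\label{theoremends}
Let $M$ be a closed affine manifold of dimension $n\geq3$.
\begin{enumerate}
 \item Assume that $\Lambda$ contains no contraction, which is the case if $M$
 has parallel volume. Then $\pi_1(M)$ and $\rho(\pi_1(M))$ have one end, and $M$
 is not the connected sum of two non-simply connected manifolds.
 \item If $\disc(M)\leq n-2$, then $\Mt$ is simply connected at infinity.
 \item If $2\disc(M)\leq n+1$, then in any connected sum decomposition
 $M=M_1\#M_2$ one of the summands is a homotopy sphere. This holds in particular
 if $M$ has a parallel pseudo-Riemannian metric of any signature, or a parallel
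 symplectic form.
\end{enumerate}
\end{theoremintro}

Theorem \ref{theoremends} is proved in Paragraph \ref{subsectionends}. It gives an
obstruction with no hypothesis on the holonomy: the connected sum of two
non-simply connected closed manifolds with vanishing first Betti numbers has no
affine structure (Corollary \ref{corollarysum}).

Two problems are not settled here. We do not answer Goldman's question when the
holonomy contains a contraction. We also do not decide the weak Markus conjecture
in discompacity three or more.

\subsection{From attractive objects to handles}
Our argument has some resemblance to the method used by Mion-Mouton \cite{mionmouton} for
Schottky subgroups of $\mathrm{PGL}_3(\R)$ acting on the flag space, which
follows \cite{frances} and is related to \cite{klp}. Diverging sequences are
sorted into asymptotic types by their Cartan projections, and each type has its
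own attractive object. Handlebodies around these objects then give the topology
of the closed quotient.

Our problem goes in the opposite direction: the closed quotient is given, and
we look for the topology of its cover. In affine geometry the attractive objects
are the degenerate ellipsoids introduced by Carri\`ere \cite{carriere}. Since
$\delta$ may be far from injective, we cannot remove neighbourhoods of them from
$\R^n$. We attach instead a Cartan projection to every point of $N$, by comparing
a metric lifted from $M$ with the Euclidean metric.

We then apply Morse theory to the squared Euclidean norm, as Andreotti and
Frankel did for Stein manifolds \cite{af}. Adding a small multiple of an
exhaustion function easily gives handles of index at most $d$. The main point is
to gain one more unit. We do this in Proposition \ref{propositioncorrection}, by
correcting the exhaustion function in the region where the Cartan projection is
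of the most degenerate type.

\subsection*{Notations and conventions}
All manifolds and tensors are smooth, and $M$ is always closed and connected. We
use the same letter $\nabla$ for the flat connection on the covers of $M$. For a
function $\varphi$, the Hessian $\nabla\dd\varphi$ is a symmetric bilinear form,
which is the usual Hessian at critical points. The interior of a subset $P$ is
denoted by $\Int P$.

\section{Dynamics in the affine space}\label{sectiondynamics}
In this section we recall the dynamical meaning of discompacity, and translate it
into a pointwise estimate on the developing covers.

\subsection{Asymptotic types and attractive objects}
Every $u\in\GL{n}$ has a Cartan decomposition
$u=k\Diag(\sigma_1(u),\dots,\sigma_n(u))\,l$ with $k,l\in\mathrm{O}(n)$.

\begin{definition}
A sequence $(u_m)$ of $\GL{n}$ is \emph{simple} if it has Cartan decompositions
whose orthogonal factors converge, and if each $\sigma_i(u_m)$ has a limit
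$s_i\in[0,+\infty]$. Its \emph{type} is the number of indices $i$ with $s_i=0$.
\end{definition}

Every sequence has a simple subsequence, so $\disc(\Lambda)$ is the largest type
of a simple sequence of $\Lambda$. The type is the codimension of the attractive
object, in the following sense (compare \cite{carriere}).

\begin{lemma}
Let $(\gamma_m)$ be affine maps whose linear parts form a simple sequence of type
$j$, and let $B$ be a closed unit ball whose centre $x$ has a convergent image
$\gamma_m(x)$. Then the accumulation points of the sequences $\gamma_m(y_m)$ with
$y_m\in B$ form a convex set, whose affine span has codimension $j$.
\end{lemma}
\begin{proof}
Up to a convergent sequence of Euclidean isometries, $\gamma_m(B)$ is the
ellipsoid $\sum_i(y_i/\sigma_{i,m})^2\leq1$, where $\sigma_{i,m}\to s_i$. Any
accumulation point satisfies
\[
 y_1=\dots=y_j=0\quad\text{and}\quad\sum_{0<s_i<\infty}(y_i/s_i)^2\leq1.
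\]
Conversely, a point satisfying these conditions with a strict inequality belongs
to the ellipsoids for all large $m$. The claim follows since the set of
accumulation points is closed.
\end{proof}

\begin{example}\label{exampledisc}
If $\Lambda$ contains no contraction, then $\sigma_n\geq1$ on $\Lambda$ and
$\disc(\Lambda)\leq n-1$. For $p\leq q$, the singular values of an element of
$\mathrm{O}(p,q)$ consist of $p$ pairs $\mathrm{e}^{\pm t_i}$ and of $q-p$ ones,
so $\disc(\mathrm{O}(p,q))=p$. Those of a symplectic matrix come in pairs
$\mathrm{e}^{\pm t_i}$, so $\disc(\mathrm{Sp}_{2m}(\R))=m$. Discompacity is
invariant under conjugation, and does not increase when passing to a subgroup.
\end{example}

\subsection{The Cartan projection of a point}
From now on and until the end of section \ref{sectionhandles}, $M$, $d$ and $N$
are as in Theorem \ref{theoremhandles}. We denote by $g_0$ the pullback to $N$ of
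a Riemannian metric of $M$, and by $h$ the pullback of the Euclidean metric by
$\delta\colon N\to\R^n$. We put
\[
 g=g_0+h\quad\text{and}\quad f=\tfrac12\lVert\delta\rVert^2,
\]
where $\lVert\cdot\rVert$ is the Euclidean norm. Then
\begin{equation}\label{eqhessian}
 \nabla h=0\quad\text{and}\quad\nabla\dd f=h.
\end{equation}
\emph{All norms $\abs{\cdot}$ of tensors are taken with respect to $g$.}

Let $A$ be the $g$-self-adjoint field of endomorphisms defined by
$h(v,w)=g(Av,w)$, and let
\[
 0<\lambda_1\leq\dots\leq\lambda_n<1
\]
be its eigenvalues. These are continuous functions on $N$, which play the role of
the Cartan projection. The next lemma is the only place where the discompacity is
used.

\begin{lemma}\label{lemmagap}
There exists $a\in(0,1)$ such that $\lambda_{d+1}\geq a$ everywhere on $N$.
\end{lemma}
\begin{proof}
It is enough to treat the case $N=\Mt$. Let $D\subset\Mt$ be a compact set whose
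translates under $\pi_1(M)$ cover $\Mt$. Choose $b>0$ with $h\geq b\,g_0$ on $D$.
Since $\disc(\Lambda)\leq d$, there exists $\sigma>0$ with
$\sigma_{d+1}\geq\sigma$ on $\Lambda$.

Write a point of $\Mt$ as $x=\gamma y$ with $y\in D$ and $\gamma\in\pi_1(M)$, and
let $u$ be the linear part of $\rho(\gamma)$. There is a subspace $V\subset\R^n$
of dimension $n-d$ on which $\lVert uv\rVert\geq\sigma\lVert v\rVert$. For
$w\in(\dd_y\delta)^{-1}(V)$ and $w'=\dd_y\gamma(w)$, the equivariance of $\delta$
and the invariance of $g_0$ give
\[
 h(w',w')=\lVert u\,\dd_y\delta(w)\rVert^2\geq\sigma^2h(w,w)
 \geq\sigma^2b\,g_0(w',w').
\]
Hence $h\geq a\,g$ on an $(n-d)$-dimensional subspace of $\mathrm{T}_x\Mt$, with
$a=\sigma^2b/(1+\sigma^2b)$. The min-max principle concludes the proof.
\end{proof}

\subsection{Tame tensors}
\begin{definition}
A tensor field $T$ on an open subset of $N$ is \emph{tame} if $\abs{\nabla^kT}$
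is bounded on this open subset for every $k\geq0$.
\end{definition}

Sums, tensor products and contractions of tame tensors are tame. If a tame field
$B$ of linear isomorphisms has a bounded inverse, then $B^{-1}$ is tame, because
$\nabla(B^{-1})=-B^{-1}(\nabla B)B^{-1}$.

A covariant tensor lifted from $M$ is tame. Indeed, its covariant derivatives are
bounded for $g_0$ by compactness of $M$, and $g\geq g_0$. The tensor $h$ is tame
because $0<h\leq g$ and $\nabla h=0$. Hence $g$, $g^{-1}$ and $A$ are tame.
Finally, $g\geq h$ gives $\abs{\dd f}^2\leq2f$. By \eqref{eqhessian}, $\dd f$ is
thus tame on each of the open sets
\[
 N_c=\{f<c\},\qquad c>0.
\]
Note that $N_c$ is in general not relatively compact in $N$.

\begin{lemma}\label{lemmaexhaustion}
There exists a smooth proper function $\varphi_0\colon N\to[1,+\infty)$ such that
$\dd\varphi_0$ is tame.
\end{lemma}
\begin{proof}
Cover $M$ by finitely many open balls whose lifts to $N$ have $g_0$-diameter at
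most $1$, and choose a partition of unity subordinate to this cover. Lifting it,
we obtain a partition of unity $(\theta_\alpha)$ of $N$, indexed by the lifted
balls $V_\alpha$. The $\theta_\alpha$ are tame with bounds independent of
$\alpha$, and the cover $(V_\alpha)$ has bounded multiplicity.

Fix $o\in N$ and $x_\alpha\in V_\alpha$. Denoting by $\dist$ the distance of
$g_0$, we put
\[
 \varphi_0=1+\sum_\alpha\dist(o,x_\alpha)\,\theta_\alpha.
\]
Then $\varphi_0\geq\dist(o,\cdot)$, so $\varphi_0$ is proper by completeness of
$g_0$. For $k\geq1$ we have $\sum_\alpha\nabla^k\theta_\alpha=0$, and thus at any
point $x$:
\[
 \nabla^k\varphi_0=\sum_{\alpha\,:\,x\in V_\alpha}
 \big(\dist(o,x_\alpha)-\dist(o,x)\big)\nabla^k\theta_\alpha.
\]
The coefficients have absolute value at most $1$, so this sum is bounded
independently of $x$.
\end{proof}

\section{Handlebodies in the developing covers}\label{sectionhandles}
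We fix $c>0$ and work on $N_c$. All constants, including those implicit in the
notation $O(\cdot)$, may depend on $c$ but not on the point of $N_c$.

\subsection{Long directions}
We introduce on $N_c$ the continuous function
\[
 s=\lambda_1+\dots+\lambda_d+\abs{\dd f}^2,
\]
and the open set $U_0=\{x\in N_c\mid s(x)<a/2\}$, which may be empty. By Lemma
\ref{lemmagap}, at each point of $U_0$ the endomorphism $A$ has $d$ eigenvalues
in $(0,a/2)$ and $n-d$ eigenvalues in $[a,1)$. We denote by $L$ the sum of the
eigenspaces of the second group, and call it the space of \emph{long directions}.
Thus
\begin{equation}\label{eqlong}
 \dim L=n-d\quad\text{and}\quad h\geq a\,g\text{ on }L.
\end{equation}
One may think of $L$ as the direction of a nearby attractive object of
codimension $d$. This distribution has no reason to be integrable.

The $g$-orthogonal projector onto $L$ is
\[
 \Pi=\frac{1}{2\pi i}\oint(z-A)^{-1}\,\dd z,
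\]
where the integral is taken on the circle of diameter $[3a/4,1+a/4]$. This circle
stays at distance at least $a/4$ from the spectrum of $A$, so $\Pi$ is smooth and
tame on $U_0$. The function $s=\tr(A(\id-\Pi))+\abs{\dd f}^2$ is therefore smooth
and tame on $U_0$ as well.

Let $G$ be the gradient of $f$ for $g$, and let $F=\Pi G$. These vector fields
are tame on $U_0$, and
\[
 \abs{G}=\abs{\dd f},\qquad\abs{F}=\abs{\dd f|_L}.
\]
The vector field $Y$ of the next lemma is, up to sign, one step of Newton's
method for the equation $F=0$ along the long directions.

\begin{lemma}\label{lemmanewton}
There exist $\tau\in(0,a/4)$ and a tame vector field $Y$ on
$U=\{x\in N_c\mid s(x)<2\tau\}$ such that
\[
 Y=O(\abs{F})\qquad\text{and}\qquad
 \nabla_vY=v+O(\abs{F}\abs{v})\quad\text{for all }v\in L.
\]
\end{lemma}
\begin{proof}
Differentiating $G=g^{-1}\dd f$ and using \eqref{eqhessian}, we get
$\nabla_vG=Av+O(\abs{G}\abs{v})$. Hence on $U_0$, for every tangent vector $v$,
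\[
 \nabla_vF=\Pi\nabla_vG+(\nabla_v\Pi)G=\Pi Av+O(\abs{G}\abs{v}).
\]
We view $\nabla F$ as the endomorphism $v\mapsto\nabla_vF$, and consider on $U_0$
the tame field of endomorphisms
\[
 B=\Pi\circ\nabla F\circ\Pi+(\id-\Pi)=\Pi A+(\id-\Pi)+O(\abs{G}).
\]
The self-adjoint endomorphism $\Pi A+(\id-\Pi)$ has its eigenvalues in $[a,1]$,
and $\abs{G}^2\leq s$. For $\tau$ small enough, $B$ is thus invertible on $U$,
with an inverse of operator norm at most $2/a$. The vector field $Y=B^{-1}F$ is
then tame on $U$, and $Y=O(\abs{F})$.

Let $v\in L$. Differentiating the identity $F=\Pi F$ gives
\[
 \nabla_vF=\Pi\nabla_vF+(\nabla_v\Pi)F=Bv+O(\abs{F}\abs{v}).
\]
Therefore
$\nabla_vY=B^{-1}\nabla_vF+(\nabla_vB^{-1})F=v+O(\abs{F}\abs{v})$.
\end{proof}

\subsection{A corrected exhaustion function}
We fix $\tau$, $U$ and $Y$ as in Lemma \ref{lemmanewton}. We now modify
$\varphi_0$ so that, where $s$ is small, its derivative in the long directions is
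dominated by that of $f$.

\begin{proposition}\label{propositioncorrection}
There exist a smooth function $\varphi\geq\varphi_0$ on $N_c$ and a constant
$C>0$ satisfying the following.
\begin{enumerate}
 \item On $N_c$, we have $\abs{\dd\varphi}\leq C$ and
 $-Cg\leq\nabla\dd\varphi\leq Cg$.
 \item On $\{s<\tau/2\}$, we have $\abs{\dd\varphi|_L}\leq C\abs{\dd f|_L}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\chi\colon\R\to[0,1]$ be a smooth function equal to $1$ on
$(-\infty,1/2]$ and to $0$ on $[1,+\infty)$. The set $\{s\leq\tau\}$ is closed in
$N_c$ and contained in $U$. The function $\chi(s/\tau)\,\dd\varphi_0(Y)$ therefore
extends by zero to a smooth tame function on $N_c$. We define
\[
 \varphi=\varphi_0-\chi(s/\tau)\,\dd\varphi_0(Y)+C_0,
\]
where the constant $C_0$ is chosen so that $\varphi\geq\varphi_0$. Then
$\dd\varphi$ is tame, which gives the first claim.

On the open set $\{s<\tau/2\}$ we have $\chi(s/\tau)=1$. For $v\in L$, Lemma
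\ref{lemmanewton} gives there
\[
 \dd\varphi(v)=\dd\varphi_0(v-\nabla_vY)-(\nabla_v\dd\varphi_0)(Y)
 =O(\abs{F}\abs{v}).
\]
This is the second claim, since $\abs{F}=\abs{\dd f|_L}$.
\end{proof}

We now choose $\varepsilon_0>0$ such that
\begin{equation}\label{eqepsilon}
 C\varepsilon_0<\min\Big(a,\ \frac{\tau}{4d},\ \frac{\sqrt{\tau}}{2}\Big).
\end{equation}
In particular $C\varepsilon_0<1$. In the following statement, the important point
is that $V$ lies in the kernel of $\dd f$.

\begin{proposition}\label{propositionpositive}
Let $\mu\in[0,\varepsilon_0]$, and let $x\in N_c$ be a point where
$\dd f+\mu\,\dd\varphi=0$. Then $h+\mu\nabla\dd\varphi$ is positive definite on
some subspace $V\subset\Ker\dd_xf$ of dimension $n-d$.
\end{proposition}
\begin{proof}
Assume first that $s(x)<\tau/2$. By the second claim of Proposition
\ref{propositioncorrection}, we have at $x$
\[
 \abs{\dd f|_L}=\mu\abs{\dd\varphi|_L}\leq C\varepsilon_0\abs{\dd f|_L}.
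\]
Since $C\varepsilon_0<1$, this forces $\dd f|_L=0$. Moreover
$h+\mu\nabla\dd\varphi\geq(a-C\varepsilon_0)g$ on $L$ by \eqref{eqlong}. We can
thus take $V=L$.

Assume now that $s(x)\geq\tau/2$. We have
$\abs{\dd f}=\mu\abs{\dd\varphi}\leq C\varepsilon_0$, so
$\abs{\dd f}^2\leq\tau/4$ by \eqref{eqepsilon}. Hence
$\lambda_1+\dots+\lambda_d\geq\tau/4$, and $\lambda_d\geq\tau/(4d)$. On the span
$V'$ of orthonormal eigenvectors for $\lambda_d,\dots,\lambda_n$ we get
\[
 h+\mu\nabla\dd\varphi\geq\Big(\frac{\tau}{4d}-C\varepsilon_0\Big)g,
\]
which is positive definite by \eqref{eqepsilon}. Since $\dim V'=n-d+1$, the
intersection $V'\cap\Ker\dd_xf$ contains a subspace $V$ of dimension $n-d$.
\end{proof}

\subsection{Proof of Theorem \ref{theoremhandles}}
Let $P\subset N$ be a non-empty compact set. We fix $c>\max_Pf$, and take
$\varphi$ and $\varepsilon_0$ as above for this value of $c$.

\subsubsection{A compact domain}
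For $\varepsilon\in(0,\varepsilon_0)$, we put
\[
 \psi=f+\varepsilon\varphi\quad\text{and}\quad K=\{x\in N_c\mid\psi(x)\leq c\}.
\]
Since $\varphi\geq\varphi_0\geq1$ and $f\geq0$, the set $K$ is a closed subset of
$\{f\leq c-\varepsilon\}\cap\{\varphi_0\leq c/\varepsilon\}$. The latter is a
compact subset of $N_c$, so $K$ is compact. We choose $\varepsilon$ such that:
\begin{enumerate}
 \item[(a)] $\psi<c$ on $P$;
 \item[(b)] $c$ is a regular value of $\psi$;
 \item[(c)] $\dd f$ does not vanish on $\psi^{-1}(c)$.
\end{enumerate}
Condition (a) holds for all small $\varepsilon$. Condition (b) says that
$\varepsilon$ is a regular value of $(c-f)/\varphi$, which holds for almost every
$\varepsilon$ by Sard's theorem. The zeros of $\dd f$ form the discrete set
$\delta^{-1}(0)$, so condition (c) excludes only countably many values. With this
choice, $K$ is a compact manifold with boundary $\partial K=\psi^{-1}(c)$, and
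$P\subset\Int K$.

\subsubsection{A function with small indices}
For $\eta>0$, we add to $f$ a logarithmic barrier and define on $\Int K$ the
function
\[
 \Theta_\eta=f-\eta\log(c-\psi).
\]
It is bounded from below and tends to $+\infty$ at $\partial K$, so its sublevel
sets are compact. With the positive function $m=\eta/(c-\psi)$, we have
\[
 \dd\Theta_\eta=\dd f+m\,\dd\psi\quad\text{and}\quad
 \nabla\dd\Theta_\eta=h+m\nabla\dd\psi+\frac{m^2}{\eta}\,\dd\psi\otimes\dd\psi.
\]
At a critical point of $\Theta_\eta$, we thus have
\begin{equation}\label{eqcritical}
 \dd f+m\,\dd\psi=0\quad\text{and}\quad
 \nabla\dd\Theta_\eta=h+m\nabla\dd\psi+\frac1\eta\,\dd f\otimes\dd f.
\end{equation}

\begin{fact}\label{factindex}
For $\eta$ small enough, the Hessian of $\Theta_\eta$ at each of its critical
points is positive definite on a subspace of dimension $n-d+1$.
\end{fact}
\begin{proof}
Suppose not. Then there are $\eta_k\to0$ and critical points $x_k$ of
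$\Theta_{\eta_k}$ where the conclusion fails. After passing to a subsequence,
$x_k$ converges to a point $x\in K$. We write $m_k=\eta_k/(c-\psi(x_k))$, and we
identify the tangent spaces near $x$ by an affine chart.

If $x\in\Int K$, then $m_k\to0$. By \eqref{eqcritical}, the Hessian at $x_k$ is
bounded from below by $h+m_k\nabla\dd\psi$, which converges to $h_x$. It is thus
positive definite for large $k$, which is a contradiction.

If $x\in\partial K$, then $\dd_x\psi$ and $\dd_xf$ are non-zero by (b) and (c). The
first equation of \eqref{eqcritical} shows that $m_k$ converges to
$m=\abs{\dd_xf}/\abs{\dd_x\psi}$, and that $\dd f+m\,\dd\psi=0$ at $x$. Put
$\mu=m\varepsilon/(1+m)\in(0,\varepsilon_0)$. Since $\psi=f+\varepsilon\varphi$,
we have at $x$
\[
 \dd f+\mu\,\dd\varphi=0\quad\text{and}\quad
 Q:=h+m\nabla\dd\psi=(1+m)(h+\mu\nabla\dd\varphi).
\]
By Proposition \ref{propositionpositive}, $Q$ is positive definite on a subspace
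$V\subset\Ker\dd_xf$ of dimension $n-d$.

Choose a vector $w$ with $\dd_xf(w)=1$. After adding to $w$ a vector of $V$, we can
assume that it is $Q$-orthogonal to $V$. For any fixed $T>\abs{Q(w,w)}$, the form
$Q+T\,\dd_xf\otimes\dd_xf$ is then positive definite on $V\oplus\R w$. By
continuity, the form $h+m_k\nabla\dd\psi+T\,\dd f\otimes\dd f$ at $x_k$ is
positive definite on $V\oplus\R w$ for large $k$. As soon as $1/\eta_k\geq T$, the
Hessian at $x_k$ is bounded from below by this form, by \eqref{eqcritical}. This
is again a contradiction, since $V\oplus\R w$ has dimension $n-d+1$.
\end{proof}

We fix $\eta$ as in Fact \ref{factindex}, and a regular value
$t>\max_P\Theta_\eta$ of $\Theta_\eta$. Then $H=\{\Theta_\eta\leq t\}$ is a
compact manifold with boundary, which contains $P$ in its interior.

We approximate $\Theta_\eta$ in the $\mathcal{C}^2$ topology on $H$ by a Morse
function which is equal to $\Theta_\eta$ near $\partial H$ and is less than $t$ on
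$\Int H$. If the approximation is close enough, each new critical point is close
to a critical point of $\Theta_\eta$, and the two Hessians are close. By Fact
\ref{factindex} and compactness, every new critical point then has index at most
$d-1$. Hence $H$ is a $(d-1)$-handlebody by Morse theory
\cite[Chapter 6]{hirsch}.

In particular, $H$ has the homotopy type of a CW-complex of dimension at most
$d-1$. Every homology class of $N$ is carried by a compact set, so $H_i(N)=0$ for
$i\geq d$. This concludes the proof of Theorem \ref{theoremhandles}.\qed

\section{Topology of closed affine manifolds}\label{sectiontopology}

\subsection{Discompacity two and proof of Theorem \ref{theoremcell}}
\label{subsectioncell}
The second sentence of Theorem \ref{theoremcell} follows from the first one and
from Example \ref{exampledisc}. The manifold $\Mt$ is simply connected, and it is
non-compact because it immerses in $\R^n$. This settles the case $n\leq2$. The
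case $n=3$ is the theorem of Choi \cite{choicover} recalled in the introduction.
For $n\geq4$, the result follows from Theorem \ref{theoremhandles} with $d=2$ and
from the next lemma, which is a standard engulfing argument.

\begin{lemma}
Let $N$ be a simply connected manifold of dimension $n\geq4$. Assume that every
compact subset of $N$ lies in an $n$-dimensional $1$-handlebody smoothly embedded
in $N$. Then $N$ is diffeomorphic to $\R^n$.
\end{lemma}
\begin{proof}
Any compact subset of $N$ lies in a connected compact subset, and thus in a
connected $1$-handlebody $H$. After cancelling the superfluous $0$-handles, $H$ is
a closed ball $D$ with finitely many $1$-handles attached. The cores
$\alpha_1,\dots,\alpha_r$ of these handles are disjoint arcs, properly embedded in
$X=N\setminus\Int D$. Since $n\geq3$, the manifold $X$ is simply connected.

Let $D'$ be a closed ball obtained by adding a collar to $D$. We choose in
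$X\cap\Int D'$ disjoint properly embedded arcs $\alpha'_1,\dots,\alpha'_r$ such
that $\alpha'_i$ agrees with $\alpha_i$ near its endpoints. The two systems of
arcs are homotopic in $X$ relative to neighbourhoods of their endpoints. A generic
homotopy of a compact one-dimensional manifold in a manifold of dimension at least
four is an isotopy. By isotopy extension, there is thus a diffeomorphism of $N$
sending $D\cup\alpha_1\cup\dots\cup\alpha_r$ into $\Int D'$.

Shrinking the $1$-handles onto their cores, we can also move $H$ by an ambient
isotopy into any neighbourhood of $D\cup\alpha_1\cup\dots\cup\alpha_r$. Hence some
diffeomorphism of $N$ sends $H$ into $\Int D'$. In other words, $H$ lies in the
interior of a smoothly embedded closed ball.

It follows that $N$ is a union of smoothly embedded closed balls $D_k$ with
$D_k\subset\Int D_{k+1}$. By the disc theorem \cite[Chapter 8]{hirsch}, each
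$D_{k+1}\setminus\Int D_k$ is diffeomorphic to $\Sn{n-1}\times[0,1]$. Thus $N$ is
obtained from $D_1$ by adding an open collar, and is diffeomorphic to $\R^n$.
\end{proof}

Goldman and Hirsch proved in \cite{gh2} that a closed affine manifold with
parallel volume which has the homotopy type of a solvmanifold is complete. In
discompacity two, we can now replace their hypothesis by one on the fundamental
group alone.

\begin{corollary}\label{corollarycomplete}
Let $M$ be a closed affine manifold with parallel volume and $\disc(M)\leq2$, for
instance a closed flat pseudo-Riemannian manifold of signature $(2,n-2)$. If
$\pi_1(M)$ is virtually solvable, then $M$ is complete.
\end{corollary}
\begin{proof}
The hypotheses and the conclusion are unchanged by passing to a finite cover. We
can thus assume that $M$ is orientable and that $\pi_1(M)$ is solvable. By Theorem
\ref{theoremcell}, $M$ is aspherical, so $\pi_1(M)$ is a Poincar\'e duality group.
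A solvable Poincar\'e duality group is polycyclic \cite{bieri}, and a polycyclic
group has a finite index subgroup which is a lattice in a simply connected
solvable Lie group \cite[Theorem 4.28]{raghunathan}. A finite cover of $M$ has
therefore the homotopy type of a compact solvmanifold, and the theorem of Goldman
and Hirsch applies to it.
\end{proof}

\subsection{Ends and proof of Theorem \ref{theoremends}}\label{subsectionends}
We first read Theorem \ref{theoremhandles} from outside the handlebodies.

\begin{proposition}\label{propositioninfinity}
Under the hypotheses of Theorem \ref{theoremhandles}, $N$ has exactly one end. If
moreover $d\leq n-2$, then $\Mt$ is simply connected at infinity.
\end{proposition}
\begin{proof}
Let $H\subset N$ be an $n$-dimensional $(d-1)$-handlebody. Turning its handle
decomposition upside down, we see that $N$ is obtained from $N\setminus\Int H$ by
attaching handles of index at least $n-d+1$.

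Since $n-d+1\geq2$, attaching these handles does not change the set of connected
components. Hence $N\setminus\Int H$ is connected, and so is its interior
$N\setminus H$. The manifold $N$ is non-compact and is exhausted by such
handlebodies, so it has one end.

If $d\leq n-2$, the handles have index at least $3$ and do not change the
fundamental group. For $N=\Mt$, all the sets $N\setminus H$ are then simply
connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremends}]
1. By Example \ref{exampledisc}, we have $\disc(M)\leq n-1$. Proposition
\ref{propositioninfinity} shows that $\Mt$ and the holonomy cover have one end.
Their deck groups $\pi_1(M)$ and $\rho(\pi_1(M))$ act properly and cocompactly, so
they have one end too. If $M=M_1\#M_2$, then $\pi_1(M)=\pi_1(M_1)*\pi_1(M_2)$. A
free product of two non-trivial groups has more than one end, so one of the
summands is simply connected.

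2. This is the second claim of Proposition \ref{propositioninfinity}, with
$d=n-2$.

3. Let $d=\lfloor(n+1)/2\rfloor$, so that $\disc(M)\leq d\leq n-1$. The powers of a
contraction form a sequence of matrices tending to zero, so $\Lambda$ contains no
contraction. By the first claim, we can assume that $M_2$ is simply connected.

The complement $M_2^\circ$ of an open ball in $M_2$ then lifts to an embedding in
$\Mt$. Collapsing the complement of the interior of this lift to a point gives a
map $\Mt\to M_2$. The composition $M_2^\circ\to\Mt\to M_2$ is surjective on $H_i$
for $i\leq n-1$. Theorem \ref{theoremhandles} therefore gives
$H_i(M_2;\mathbb{K})=0$ for $d\leq i\leq n-1$ and for every field $\mathbb{K}$.

By Poincar\'e duality, these groups also vanish for $1\leq i\leq n-d$. Since
$n-d\geq d-1$, they vanish for all $1\leq i\leq n-1$. Hence $M_2$ is a simply
connected integral homology sphere, that is a homotopy sphere. The last sentence
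of the claim follows from Example \ref{exampledisc}.
\end{proof}

\begin{corollary}\label{corollarysum}
Let $M_1$ and $M_2$ be closed connected manifolds of dimension $n\geq3$. Assume
that neither is simply connected, and that both have vanishing first Betti number.
Then $M_1\#M_2$ has no affine structure.
\end{corollary}
\begin{proof}
Every morphism from $\pi_1(M_1\#M_2)$ to $\R$ is trivial. For any affine
structure, $\log\abs{\det}$ would thus vanish on $\Lambda$. The structure would
have parallel volume, contradicting the first claim of Theorem
\ref{theoremends}.
\end{proof}

\begin{remark}
The hypothesis of the first claim of Theorem \ref{theoremends} cannot be dropped
from the statement about ends, since the fundamental group of a Hopf manifold of
dimension at least three has two ends. What the theorem shows is that, in every
dimension $n\geq3$, the fundamental group of a closed affine manifold can have
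more than one end only if its linear holonomy contains a contraction.
\end{remark}

\end{document}
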